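\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hmargin=2cm,vmargin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\mbR}{\mathbb R}
\newcommand{\mbT}{\mathbb T}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbC}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\op}{\mathrm{op}}
\newcommand{\loc}{\mathrm{loc}}
\def\d{{\partial}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

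\begin{document}

\title{Sharp well-posedness for the noncommutative KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the lowest Sobolev regularity at which the KdV equation with values in Hermitian matrices, or in self-adjoint Hilbert--Schmidt operators, is well-posed. On the line, we prove global well-posedness in $H^{-1}$, which extends the theorem of Killip and Vi\c{s}an to the noncommutative setting. On the circle, the answer differs from the scalar one: the equation is globally well-posed in $H^{-1/2}$ and, already for $2\times 2$ matrices, ill-posed in $H^s$ for every $s<-\frac12$. The well-posedness results are obtained by applying the Phragm\'en--Lindel\"of principle to the space-time transfer matrices of two solutions.
\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}

The Killip--Vi\c{s}an theorem \cite{KV19} says that the flow of the Korteweg--de Vries equation
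$$
q_t=-q_{xxx}+6qq_x
$$
extends continuously from smooth real functions on the line to the Sobolev space $H^{-1}(\mbR)$. On the circle $\mbT=\mbR/\mbZ$, the same statement had been proved by Kappeler and Topalov \cite{KT06}. Both results rely on integrability. Perturbative methods stop at the exponents $-\frac34$ on the line and $-\frac12$ on the circle \cite{KPV96,CKSTT03}, below which the flow is not uniformly continuous on bounded sets \cite{CCT03}.\\

In this paper, we solve the corresponding problem for the noncommutative KdV equation
\begin{gather}\label{eq:ncKdV}
q_t=-q_{xxx}+3(qq_x+q_xq),
\end{gather}
where $q$ takes values in Hermitian $N\times N$ matrices or, for $N=\infty$, in self-adjoint Hilbert--Schmidt operators. This equation goes back to Lax \cite{Lax68}, and its scattering theory and algebraic structure have been studied extensively (see, e.g., \cite{WK74,CD77,Mar88,OS98}). The perturbative local theory applies to it without change on the line, and for data of mean zero on the circle. For $N\ge2$, we know of no earlier well-posedness result below the perturbative exponents.\\

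Our first result, Theorem~\ref{theorem:line}, says that \eqref{eq:ncKdV} is globally well-posed in $H^{-1}(\mbR)$ for all $1\le N\le\infty$. This is optimal, since the scalar equation is ill-posed in $H^s(\mbR)$ for $s<-1$ \cite{Mol11}. Our second result, Theorem~\ref{theorem:circle}, says that for $N\ge2$ and $s<0$ the equation is well-posed in $H^s(\mbT)$ if and only if $s\ge-\frac12$. So the Kappeler--Topalov theorem fails for matrices. The obstruction is the matrix
$$
\cA(q)=\int_\mbT q\,\d_x^{-1}q\,dx,
$$
which vanishes in the scalar case and is discontinuous on $H^s(\mbT)$ for $s<-\frac12$. Its role resembles that of the momentum in Chapouto's nonexistence theorem for the complex modified KdV equation \cite{Cha21}.\\

The new difficulty is visible after the Miura substitution $q=w_x+w^2-2\kappa w$, which turns $q\in H^{-1}$ into $w\in L^2$. The equation for $w$ contains the term $w^2w_x+w_xw^2$. For scalars, this is a total derivative, and for matrices it is not.\\

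Our a priori estimates are matrix versions of known arguments. The use of the Miura variable and of Kato's local smoothing \cite{Kat83} at the level of $H^{-1}$ comes from \cite{BK15} (see also \cite{KKL23}). Conserved norms of negative order were constructed in \cite{KVZ18,KoT18}, and the use of equicontinuity comes from \cite{KV19}. To compare two solutions, however, we use neither the commuting flows of \cite{KV19} nor the Birkhoff coordinates of \cite{KT06}. We show that the ratio of their space-time transfer matrices is an entire function of order at most $\frac32$ of the spectral parameter. When the initial data approach each other, this ratio is controlled in a large sector, and the Phragm\'en--Lindel\"of principle determines its first block row. This is a time-dependent form of a classical argument for the Borg--Marchenko uniqueness theorem (see \cite{Ben01}). Weyl functions were used to construct scalar KdV flows in \cite{Ryb11,Kot23}. For $N=1$, our argument gives another proof of the Killip--Vi\c{s}an theorem on the line.\\


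\section{The noncommutative KdV equation and the Riccati variable}

In this section, we state the two theorems, introduce the Riccati variable, and derive the a priori estimates.\\

We write $X$ for $\mbR$ or $\mbT$ and regard functions on $\mbT$ as periodic functions on $\mbR$. A prime denotes the $x$-derivative. The Hilbert--Schmidt norm of a matrix is denoted by $|\cdot|$, the operator norm by $|\cdot|_\op$, and $\|\cdot\|_p$ is the $L^p(X)$ norm built from $|\cdot|$. The constants implicit in $\lesssim$, $\approx$, and $O(\cdot)$ never depend on the size of the matrices.\\

\subsection{Smooth solutions and the main theorems}

For finite $N$, let $\fh_N$ be the space of Hermitian $N\times N$ matrices and let $\cS:=\bigcap_sH^s(X;\fh_N)$. For $N=\infty$, let $\fh_N$ be the space of self-adjoint Hilbert--Schmidt operators on $\ell^2$, and let $\cS$ be the union of the previous spaces, with matrices placed in the upper left corner. In all cases, $\cS$ is dense in $H^s:=H^s(X;\fh_N)$.\\

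The operator $h\mapsto qh+hq$ is symmetric for the trace inner product. Therefore, the usual energy method \cite{BS75,Kat83} gives a unique local smooth solution of \eqref{eq:ncKdV} for each datum in $\cS$, which persists while its $H^2$ norm is bounded. As in the scalar case, this norm is controlled by the conserved quantities
$$
\int\tr q^2\,dx,\qquad \int\tr\left((q')^2+2q^3\right)dx,\qquad\int\tr\left((q'')^2+10q(q')^2+5q^4\right)dx.
$$
We obtain a global flow $\Phi_t\colon\cS\to\cS$.

\begin{definition}
Equation \eqref{eq:ncKdV} is {\it globally well-posed} in $H^s$ if, for every $T>0$, the map $q\mapsto(\Phi_tq)_{|t|\le T}$ extends from $\cS$ to a continuous map $H^s\to C([-T,T];H^s)$.
\end{definition}

\begin{theorem}\label{theorem:line}
Let $1\le N\le\infty$ and $-1\le s<0$. Then equation \eqref{eq:ncKdV} is globally well-posed in $H^s(\mbR;\fh_N)$. The resulting solutions belong to $L^2_\loc(\mbR^2)$ and satisfy $q_t=-q'''+3(q^2)'$ in the sense of distributions.
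\end{theorem}

\begin{theorem}\label{theorem:circle}
Consider equation \eqref{eq:ncKdV} on the circle.
\begin{enumerate}
\item For $1\le N\le\infty$ and $-\frac12\le s<0$, it is globally well-posed in $H^s(\mbT;\fh_N)$.
\item Let $N\ge 2$, and let $q\in\cS$ have mean zero and at least one value that is not a multiple of the identity. Then there are $q_n\in\cS$ of mean zero, converging to $q$ in $H^s$ for all $s<-\frac12$, with the following property: for every $T>0$, there is $t\in(0,T]$ such that $\Phi_tq_n$ does not converge to $\Phi_tq$ in the sense of distributions.
\end{enumerate}
\end{theorem}

Note that part (1) places no restriction on the mean, although a non-scalar mean cannot be removed by a Galilean transformation.\\

Put $s_\mbR:=-1$ and $s_\mbT:=-\frac12$. For $k\ge1$, let
$$
\|q\|_{s,k}^2:=\int(\xi^2+k^2)^s|\widehat q(\xi)|^2d\xi,
$$
with a sum over $\xi\in2\pi\mbZ$ if $X=\mbT$. For $s<0$, a subset $\cQ\subset H^s$ will be called {\it equicontinuous} if $\sup_{q\in\cQ}\|q\|_{s,k}\to0$ as $k\to\infty$. Equicontinuous sets are bounded, and precompact sets are equicontinuous. A bounded subset of $H^{-1/2}$ is equicontinuous in $H^{-1}$. Splitting the frequencies at $|\xi|=k$, we get
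\begin{gather}\label{eq:splitting}
\|h\|_{H^s}^2\le 2k^2\|h\|_{H^{-1}}^2+2\|h\|_{s,k}^2,\qquad -1\le s<0.
\end{gather}

\subsection{The Riccati equation}

Let
$$
\Sigma:=\left\{\kappa\in\mbC\ :\ |\kappa|\ge3,\ |\re\kappa|\ge\tfrac13|\kappa|\right\},\qquad R_\kappa:=(\d_x-2\kappa)^{-1},\quad\kappa\in\Sigma.
$$
We have $\|R_\kappa q\|_2\approx\|q\|_{-1,|\kappa|}$, and $\|R_\kappa q\|_2=\|q\|_{-1,2\kappa}$ for $\kappa>0$. The operator $R_\kappa$ is the convolution over $\mbR$ with a scalar kernel bounded by $e^{-2|\kappa||x|/3}$. By Young's inequality,
\begin{gather}\label{eq:Young}
\|R_\kappa h\|_2\le C_0\min\left(\frac{\|h\|_1}{|\kappa|^{1/2}},\frac{\|h\|_2}{|\kappa|}\right),\qquad \|R_\kappa h\|_\infty\le C_0\min\left(\|h\|_1,\frac{\|h\|_2}{|\kappa|^{1/2}}\right),
\end{gather}
with an absolute constant $C_0$.\\

Let $\omega(x):=e^{-|x|}$ if $X=\mbR$, and $\omega:=1$ if $X=\mbT$. Since $\omega(x)\le e^{|x-y|}\omega(y)$ and $|\kappa|\ge3$, we can choose $C_0$ so that \eqref{eq:Young} also holds with every norm $\|h\|_p$ replaced by $\|\omega|h|_\op\|_{L^p(X)}$. Define
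$$
\|h\|_\omega:=\big\|\omega|h|_\op\big\|_{L^2(X)},\qquad \|q\|_\loc:=\|R_3q\|_\omega\lesssim\|q\|_{H^{-1}}.
$$
By the resolvent identity, $\|R_\kappa q\|_\omega$ is comparable with $\|q\|_\loc$ for each fixed $\kappa\in\Sigma$.\\

Put $r_\kappa:=|\kappa|^{1/2}/(4C_0)$. We call $\kappa\in\Sigma$ {\it admissible} for $q\in H^{-1}$ if $\|R_\kappa q\|_2\le r_\kappa/2$. Every sufficiently large $\kappa\in\Sigma$ is admissible for all $q$ in a given bounded subset of $H^{-1}$.

\begin{proposition}\label{proposition:Riccati}
If $\kappa$ is admissible for $q$, then the equation
\begin{gather}\label{eq:Riccati}
w'+w^2-2\kappa w=q
\end{gather}
has a unique solution $w=w_\kappa(q)$ with $\|w\|_2\le r_\kappa$. It is Hermitian for real $\kappa$, and
\begin{gather}\label{eq:two-sided}
\tfrac34\|w\|_2\le\|R_\kappa q\|_2\le\tfrac54\|w\|_2.
\end{gather}
If $\kappa$ is also admissible for $\widetilde q$, and $\widetilde w=w_\kappa(\widetilde q)$, then
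\begin{gather}\label{eq:difference}
\tfrac12\|w-\widetilde w\|\le\|R_\kappa(q-\widetilde q)\|\le\tfrac32\|w-\widetilde w\|
\end{gather}
for both norms $\|\cdot\|_2$ and $\|\cdot\|_\omega$.
\end{proposition}
\begin{proof}
Equation \eqref{eq:Riccati} is equivalent to $w=R_\kappa q-R_\kappa w^2$. On the ball of radius $r_\kappa$, estimate \eqref{eq:Young} gives $\|R_\kappa w^2\|_2\le\frac14\|w\|_2$ and, for both norms,
\begin{gather}\label{eq:contraction}
\|R_\kappa(we+e\widetilde w)\|\le\tfrac12\|e\|.
\end{gather}
Since $w^2-\widetilde w^2=we+e\widetilde w$ for $e=w-\widetilde w$, the contraction principle applies and gives all the statements.
\end{proof}

If $q(t)$ is a smooth solution of \eqref{eq:ncKdV}, then the implicit function theorem and bootstrapping in \eqref{eq:Riccati} show that $w_\kappa(q(t))$ is a smooth function of $t$ with values in $\bigcap_sH^s$, as long as $\kappa$ stays admissible.

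\begin{proposition}\label{proposition:evolution}
Let $q$ be a smooth solution, and let $\kappa$ be admissible on a time interval containing $0$. Then, on this interval, $w=w_\kappa(q)$ satisfies
\begin{gather}\label{eq:Gardner}
w_t=-w'''+3(w^2w'+w'w^2)-6\kappa(w^2)',
\end{gather}
and there is a unique invertible matrix function $f=f_\kappa(x,t)$, $x\in\mbR$, such that
\begin{gather}\label{eq:f}
f'=wf,\qquad f_t=-f'''+3qf',\qquad f(0,0)=1.
\end{gather}
\end{proposition}
\begin{proof}
Fix $t$ and let $f$ be any invertible solution of $f'=wf$. Then $\cL f=0$, where $\cL:=\d_x^2-2\kappa\d_x-q$. Differentiating this equation, we find
$$
\cL f'''=q'''f+3q''f'+3q'f'',\qquad \cL(qf')=q''f'+q'f''+(q^2)'f.
$$
Hence $\cL(-f'''+3qf')=q_tf$. We also have $-f'''+3qf'=bf$, where
$$
b:=-w''+w'w-ww'+2w^3-6\kappa w^2.
$$
Put $\cD e:=e'+we+ew-2\kappa e$. For any matrix function $c$, a direct computation gives $\cL(cf)=\big(\cD(c'+[c,w])\big)f$. Taking $c=b$, we obtain
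$$
\cD(b'+[b,w])=q_t=\cD w_t.
$$
By \eqref{eq:contraction}, $\cD$ is injective on $L^2$, so $w_t=b'+[b,w]$. Expanded, this is \eqref{eq:Gardner}. It is also the compatibility condition for the system $f'=wf$, $f_t=bf$.
\end{proof}

\subsection{A priori estimates}

For real $\kappa$, equation \eqref{eq:Gardner} and the cyclicity of the trace give
\begin{gather}\label{eq:microscopic}
\d_t|w|^2=\d_x\left(-(|w|^2)''+3|w'|^2+3|w^2|^2-8\kappa\tr w^3\right).
\end{gather}
In particular, $\|w\|_2$ is conserved while $\kappa$ is admissible.

\begin{proposition}\label{proposition:orbits}
Let $-1\le s<0$ and $\cQ\subset\cS$. If $\cQ$ is bounded, respectively equicontinuous, in $H^s$, then so is $\bigcup_{t\in\mbR}\Phi_t\cQ$.
\end{proposition}
\begin{proof}
For all large real $\kappa$, we have $\|R_\kappa q\|_2\le r_\kappa/4$ on $\cQ$. While $\kappa$ is admissible for $\Phi_tq$, conservation of $\|w\|_2$ and \eqref{eq:two-sided} give
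$$
\|R_\kappa\Phi_tq\|_2\le\tfrac53\|R_\kappa q\|_2<r_\kappa/2.
$$
By continuity, this holds for all $t$. Thus $\|\Phi_tq\|_{-1,k}\le2\|q\|_{-1,k}$ for all $t$ and all $k\ge k_0(\cQ)$, which settles the case $s=-1$. For $-1<s<0$, we combine this with
$$
\|q\|_{s,k}^2\approx\int_k^\infty\|q\|_{-1,\mu}^2\,\mu^{2s+1}d\mu,
$$
where the constants depend only on $s$.
\end{proof}

By an {\it invariant family} we will mean a subset $\cQ\subset\cS$ that is invariant under the flow and bounded in $H^{s_X}$. We call it equicontinuous if it is equicontinuous in $H^{s_X}$.\\

Given an invariant family, we fix a large real number $\vk$ such that all $\kappa\in\Sigma$ with $|\kappa|\ge\vk$ are admissible on $\cQ$, and we consider only these $\kappa$. We also fix $T>0$ and a bounded open interval $J\supset[0,1]$. From now on, implicit constants may depend on $\cQ$, $\vk$, $T$, and $J$, and all estimates are uniform over the solutions $q(t)\in\cQ$. By \eqref{eq:two-sided}, we have $\|w_\kappa\|_2\lesssim1$. For an equicontinuous family, $\|w_\kappa\|_2\to0$ as $|\kappa|\to\infty$.

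\begin{proposition}\label{proposition:smoothing}
Let $X=\mbR$ and $\sigma(x):=\cosh^{-2}x$. On an invariant family,
\begin{gather}\label{eq:smoothing}
\int_{-T}^T\int\sigma|q|^2\,dx\,dt\lesssim1.
\end{gather}
If the family is equicontinuous, then, uniformly on it,
\begin{gather}\label{eq:high smoothing}
\int_{-T}^T\int\sigma|q+2\kappa w_\kappa|^2\,dx\,dt\to0\qquad\text{as }\kappa\to+\infty.
\end{gather}
\end{proposition}
\begin{proof}
For real $\kappa\ge\vk$, put
$$
\eps:=\|w\|_2,\qquad D_1^2:=\iint\sigma|w'|^2,\qquad D_2^2:=\iint\sigma|w^2|^2,
$$
where the integrals are taken over $\mbR\times[-T,T]$. Integrating \eqref{eq:microscopic} against $\tanh x$, we get
\begin{gather}\label{eq:Kato}
3D_1^2+3D_2^2\le 8\kappa\iint\sigma\tr w^3+O(\eps^2).
\end{gather}
Take $\kappa=\vk$ and use $8\kappa|\tr w^3|\le|w^2|^2+16\kappa^2|w|^2$. We obtain $D_1+D_2\lesssim1$, and \eqref{eq:smoothing} follows from \eqref{eq:Riccati}.\\

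Now let $\kappa\to+\infty$, so that $\eps\to0$. We have $8\kappa\tr w^3=4\tr\big(w^2(w'+w^2-q)\big)$. Hence \eqref{eq:Kato}, \eqref{eq:smoothing}, and the Cauchy--Schwarz inequality give
$$
D_1^2\lesssim\eps^2+D_2^2+D_2.
$$
On the other hand, $\sup_x\sigma|w|^2\lesssim\eps^2+\eps\|\sigma^{1/2}w'\|_2$, so
$$
D_2^2\lesssim\eps^4+\eps^3D_1.
$$
These two inequalities show first that $D_1$ is bounded, then that $D_2\to0$, and finally that $D_1\to0$. Since $q+2\kappa w=w'+w^2$, this proves \eqref{eq:high smoothing}.
\end{proof}

The nonlinear term in the equation for $f_t$ in \eqref{eq:f} is $3qwf$. To measure it, we define
$$
\rho_\kappa(t):=\sup\left\{\Big|\int_Jq(t)\,w_\kappa(t)\,h\,dx\Big|_\op\ :\ h\in H^1_0(J),\ \int_J|h'|_\op^2\,dx\le1\right\},
$$
where $h$ is matrix-valued. The next proposition is where the exponent $s_X$ enters.

\begin{proposition}\label{proposition:product}
On an equicontinuous invariant family, $\int_{-T}^T\rho_\kappa\,dt\to0$ uniformly as $|\kappa|\to\infty$ in $\Sigma$.
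\end{proposition}
\begin{proof}
On the line, $\rho_\kappa(t)\lesssim\|q(t)\|_{L^2(J)}\|w_\kappa(t)\|_2$, and we use \eqref{eq:smoothing}.\\

On the circle, let $h^\circ$ be the periodization of $h$. Right multiplication by $h^\circ$ is uniformly bounded on $L^2(\mbT)$ and on $H^1(\mbT)$, and hence on $H^{1/2}(\mbT)$. Therefore,
$$
\rho_\kappa\lesssim\|q\|_{H^{-1/2}}\|w_\kappa\|_{H^{1/2}}.
$$
From $w=R_\kappa q-R_\kappa w^2$ and the Sobolev inequality $\|w\|_4^2\lesssim\|w\|_2\|w\|_{H^{1/2}}$, we get
$$
\|w\|_{H^{1/2}}\lesssim\|q\|_{-1/2,|\kappa|}+|\kappa|^{-1/2}\|w\|_2\|w\|_{H^{1/2}}.
$$
For large $|\kappa|$, the last term can be absorbed. So, on any invariant family,
\begin{gather}\label{eq:half}
\|w_\kappa\|_{H^{1/2}}\lesssim\|q\|_{-1/2,|\kappa|}.
\end{gather}
By equicontinuity, the right-hand side tends to zero uniformly.
\end{proof}

\bigskip


\section{The transfer matrix and local stability}

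Here, we prove that the flow is uniformly continuous for the norm $\|\cdot\|_\loc$ on equicontinuous sets. We need two facts about the transfer matrix of the Lax pair: a rough bound for all values of the spectral parameter, and asymptotics in a sector. We keep an invariant family $\cQ$ and put $v:=w_\vk(q)$.\\

\subsection{The growth of the transfer matrix}

Equation \eqref{eq:ncKdV} is the compatibility condition for the Lax system
\begin{gather}\label{eq:Lax}
\psi''=(q+\lambda)\psi,\qquad \psi_t=-4\psi'''+3q\psi'+3(q\psi)'=(2q-4\lambda)\psi'-q'\psi,\qquad\lambda\in\mbC.
\end{gather}
For a vector solution $\psi$, put $\varphi:=\psi'-v\psi$. The {\it transfer matrix} $\Psi$ is defined by
$$
\begin{pmatrix}\psi\\ \varphi\end{pmatrix}(x,t)=\Psi(x,t;\lambda)\begin{pmatrix}\psi\\ \varphi\end{pmatrix}(0,0).
$$
It is invertible, and both $\Psi$ and $\Psi^{-1}$ are entire functions of $\lambda$.

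\begin{proposition}\label{proposition:growth}
There is a constant $C$ such that
$$
|\Psi(x,t;\lambda)^{\pm1}|_\op\le Ce^{C|\lambda|^{3/2}}
$$
for all solutions in $\cQ$ and all $x\in J$, $|t|\le T$, $\lambda\in\mbC$.
\end{proposition}
\begin{proof}
Let $\ell:=\eta(1+|\lambda|)^{-1/2}$, where $0<\eta<1$ is a small constant, and let $Z:=(\psi,\ell\varphi)$. Since $q=v'+v^2-2\vk v$, the first equation in \eqref{eq:Lax} reads
$$
Z'=\frac1\ell\begin{pmatrix}0&1\\0&0\end{pmatrix}Z+\begin{pmatrix}v&0\\ \ell(\lambda-2\vk v)&-v\end{pmatrix}Z.
$$
The integral of the operator norm of the last matrix over any interval of length $\ell$ is $O(\eta^{1/2})$. By Gronwall's inequality, for any $x_0$ and $0\le y\le1$ we have
\begin{gather}\label{eq:short interval}
|Z(x_0+\ell y)|\approx|Z(x_0)|,\qquad \psi(x_0+\ell y)=\psi(x_0)+y\ell\varphi(x_0)+O(\eta^{1/2})|Z(x_0)|.
\end{gather}
Fix a nonnegative $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$ and put $\chi_\ell(x):=\chi(x/\ell)$. The quadratic form $\int\chi(y)|a+yb|^2dy$ is comparable with $|a|^2+|b|^2$. So we can fix $\eta$ such that
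$$
I(t):=\int\chi_\ell|\psi(x,t)|^2dx\approx\ell\,|Z(0,t)|^2.
$$
Since $q$ is Hermitian, the second equation in \eqref{eq:Lax} gives
$$
\frac{dI}{dt}=\int\left(4\chi_\ell'''|\psi|^2-12\chi_\ell'|\psi'|^2-6\chi_\ell'\,\psi^*q\psi\right)dx.
$$
On $(0,\ell)$, we have $|\psi|\lesssim|Z(0,t)|$ and $\|\psi'\|_{L^2(0,\ell)}\lesssim\ell^{-1/2}|Z(0,t)|$. Thus the first two terms contribute $O(\ell^{-2})|Z(0,t)|^2$. In the third one, we substitute $q=v'+v^2-2\vk v$ and integrate the term with $v'$ by parts. The result is $O(\ell^{-3/2})|Z(0,t)|^2$.\\

Hence $|dI/dt|\lesssim\ell^{-3}I$. For a nonzero solution, the ratio $|Z(0,t)|/|Z(0,0)|$ and its inverse are therefore at most $e^{O(\ell^{-3})}$. Finally, we pass from $(0,t)$ to $(x,t)$ by applying \eqref{eq:short interval} $O(\ell^{-1})$ times.
\end{proof}

\subsection{Asymptotics in a sector}

By \eqref{eq:Riccati} and \eqref{eq:f}, the matrix function
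$$
\psi_\kappa:=e^{-\vartheta}f_\kappa,\qquad\vartheta:=\kappa x-4\kappa^3t,
$$
solves \eqref{eq:Lax} with $\lambda=\kappa^2$. It satisfies $\psi_\kappa'-v\psi_\kappa=m_\kappa\psi_\kappa$, where $m_\kappa:=w_\kappa-v-\kappa$. Using the two solutions $\psi_{\pm\kappa}$, we obtain
\begin{gather}\label{eq:factorization}
\Psi(x,t;\kappa^2)\,M(0,0)=M(x,t)\begin{pmatrix}e^{-\vartheta}f_\kappa&0\\0&e^{\vartheta}f_{-\kappa}\end{pmatrix},\qquad M:=\begin{pmatrix}1&1\\m_\kappa&m_{-\kappa}\end{pmatrix}.
\end{gather}
Note that $m_\vk=-\vk$ for every solution, so
\begin{gather}\label{eq:special column}
\Psi(x,t;\vk^2)\begin{pmatrix}1\\-\vk\end{pmatrix}=e^{-\vk x+4\vk^3t}\begin{pmatrix}f_\vk\\-\vk f_\vk\end{pmatrix}.
\end{gather}
Together with Proposition~\ref{proposition:growth}, this gives
\begin{gather}\label{eq:f bounded}
|f_\vk(x,t)^{\pm1}|_\op\lesssim1,\qquad x\in J,\quad|t|\le T.
\end{gather}

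Subtracting the Riccati equations for $w_\kappa$ and $v$, we get
\begin{gather}\label{eq:m}
m_\kappa+\kappa=R_\kappa\left(v^2-w_\kappa^2+2(\kappa-\vk)v\right).
\end{gather}
This formula, the weighted form of \eqref{eq:Young}, and \eqref{eq:difference} show that for two solutions $q,\widetilde q$ in $\cQ$ we have
\begin{gather}\label{eq:m difference}
|m_\kappa(0,0)-\widetilde m_\kappa(0,0)|_\op\le C_\kappa\|q(0)-\widetilde q(0)\|_\loc,
\end{gather}
where the constant is allowed to depend on $\kappa$.

\begin{proposition}\label{proposition:asymptotics}
Suppose that $\cQ$ is equicontinuous. As $|\kappa|\to\infty$ in $\Sigma$, we have
$$
m_\kappa(x,t)=-\kappa+O(|\kappa|^{1/2}),\qquad f_\kappa(x,t)=1+o(1)
$$
in the operator norm, uniformly over the solutions in $\cQ$ and over $x\in J$, $|t|\le T$.
\end{proposition}
\begin{proof}
The first formula follows from \eqref{eq:m} and \eqref{eq:Young}.\\

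Let $\eps:=\sup_\cQ\|w_\kappa\|_2$, so that $\eps\to0$. Since $f'=wf$, we have $f(x,t)f(y,t)^{-1}=1+O(\eps)$ for $x,y\in J$. With $\chi$ as above, the average $a(t):=\int\chi(x)f(x,t)\,dx$ is therefore invertible for large $|\kappa|$, and
$$
h:=fa^{-1}=1+O(\eps)\quad\text{on }J,\qquad h'=wh.
$$
By \eqref{eq:f},
$$
\frac{da}{dt}\,a^{-1}=-\int\chi''wh\,dx+3\int qw\,\chi h\,dx.
$$
The operator norm of the right-hand side is $O(\eps+\rho_\kappa(t))$. Proposition~\ref{proposition:product} and Gronwall's inequality give $a(t)a(0)^{-1}=1+o(1)$. Since $a(0)=h(0,0)^{-1}=1+O(\eps)$, we conclude that $f=ha=1+o(1)$.
\end{proof}

\subsection{Local stability}

\begin{proposition}\label{proposition:stability}
Let $q_n,\widetilde q_n\in\cS$ lie in an equicontinuous subset of $H^{s_X}$, and suppose that $\|q_n-\widetilde q_n\|_\loc\to0$. Then, for every $T>0$,
$$
\sup_{|t|\le T}\|\Phi_tq_n-\Phi_t\widetilde q_n\|_\loc\to0.
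$$
\end{proposition}
\begin{proof}
By Proposition~\ref{proposition:orbits}, all these solutions lie in an equicontinuous invariant family. If $N=\infty$, we regard $q_n$ and $\widetilde q_n$ as matrices of a common finite size, which may depend on $n$.\\

Take any points $(x_n,t_n)\in J\times[-T,T]$, and let $G_n(\lambda)$ be the first block row of
$$
\Psi_n(x_n,t_n;\lambda)\,\widetilde\Psi_n(x_n,t_n;\lambda)^{-1}-1.
$$
We claim that $|G_n(\vk^2)|_\op\to0$.\\

Put $S:=\diag(1,\kappa)$, in block form. By Proposition~\ref{proposition:asymptotics},
$$
S^{-1}M=\begin{pmatrix}1&1\\-1&1\end{pmatrix}+O(|\kappa|^{-1/2}),
$$
so $M$ is invertible for large $|\kappa|$. Let $F:=\diag(f_\kappa,f_{-\kappa})$ and $\Theta:=\diag(e^{-\vartheta},e^\vartheta)$. By \eqref{eq:factorization},
$$
\Psi_n\widetilde\Psi_n^{-1}=M_nF_n\,\Theta\left[M_n(0,0)^{-1}\widetilde M_n(0,0)\right]\Theta^{-1}\widetilde F_n^{-1}\widetilde M_n^{-1},
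$$
where the factors outside the brackets are evaluated at $(x_n,t_n)$. For a fixed large $\kappa$, these factors are bounded, and the expression in brackets tends to $1$ by \eqref{eq:m difference}. Moreover,
$$
M_nF_n\widetilde F_n^{-1}\widetilde M_n^{-1}=S\,(1+o(1))\,S^{-1}\qquad\text{as }|\kappa|\to\infty,
$$
uniformly in $n$. The first block row of the last matrix is $(1,0)+o(1)$. Therefore,
\begin{gather}\label{eq:decay}
\limsup_{n\to\infty}|G_n(\kappa^2)|_\op\to0\qquad\text{as }|\kappa|\to\infty\text{ in }\Sigma.
\end{gather}

Choose unit vectors $a_n,b_n$ such that $a_n^*G_n(\vk^2)b_n=|G_n(\vk^2)|_\op$, and put $g_n(\lambda):=a_n^*G_n(\lambda)b_n$. By Proposition~\ref{proposition:growth}, these scalar entire functions satisfy $|g_n(\lambda)|\le Ce^{C|\lambda|^{3/2}}$, so they form a normal family. Let $g$ be any limit point. Since $\cos\frac{3\pi}8>\frac13$, property \eqref{eq:decay} shows that $g(\lambda)\to0$ as $\lambda\to\infty$ in the sector $|\arg\lambda|\le\frac{3\pi}4$. The complementary sector has opening $\frac\pi2<\frac{2\pi}3$, and $g$ has order at most $\frac32$. By the Phragm\'en--Lindel\"of principle, $g$ is bounded there too. By Liouville's theorem, $g=0$. This proves the claim.\\

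Write $f_n$ and $\widetilde f_n$ for the functions $f_\vk$ of the two solutions. The product $G_n\widetilde\Psi_n$ is the first block row of $\Psi_n-\widetilde\Psi_n$. Since the points $(x_n,t_n)$ and the interval $J$ were arbitrary, the claim and \eqref{eq:special column} imply that
\begin{gather}\label{eq:f converge}
|f_n-\widetilde f_n|_\op\to0\quad\text{uniformly on compact subsets of }\mbR\times[-T,T].
\end{gather}

It remains to pass from $f$ to $v=f'f^{-1}$. On our family, $\|v(\cdot+y)-v\|_2\to0$ uniformly as $y\to0$. Indeed, $v=R_\vk q-R_\vk v^2$. For the first term, we use equicontinuity and the Plancherel theorem. The second term is the convolution of a fixed $L^2$ function with a function bounded in $L^1$.\\

By \eqref{eq:f bounded}, the functions $f$ are locally bounded and H\"older continuous in $x$, uniformly on the family. So the functions $f'=vf$ also have a common modulus of continuity under translations in $L^2(J)$, taken with the operator norm. Hence the difference quotients $(f(\cdot+y)-f)/y$ converge to $f'$ in this space, uniformly on the family and in $|t|\le T$. Together with \eqref{eq:f converge}, this gives $f_n'-\widetilde f_n'\to0$ in the same space, uniformly in $t$. By the identity
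$$
v_n-\widetilde v_n=\left(f_n'-\widetilde f_n'-\widetilde v_n(f_n-\widetilde f_n)\right)f_n^{-1},
$$
the same is true for $v_n-\widetilde v_n$. Since $J$ is arbitrary and $v_n,\widetilde v_n$ are bounded in $L^2(X)$, we get $\sup_{|t|\le T}\|v_n-\widetilde v_n\|_\omega\to0$. The proposition now follows from \eqref{eq:difference}.
\end{proof}

\bigskip


\section{Local stability implies global well-posedness}

The goal of this section is to prove Theorem~\ref{theorem:line} and part (1) of Theorem~\ref{theorem:circle}. Convergence for $\|\cdot\|_\loc$ does not prevent mass from escaping to spatial infinity, or from spreading over the matrix entries when $N=\infty$. We exclude both possibilities by running the flow backwards.\\

A sequence that is bounded in $L^2$ and Cauchy for $\|\cdot\|_\omega$ converges, both for $\|\cdot\|_\omega$ and weakly in $L^2$, to an element of $L^2$. The same then holds with $L^2$ and $\|\cdot\|_\omega$ replaced by $H^{-1}$ and $\|\cdot\|_\loc$.\\

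On a closed ball of $H^{-1}$, fix a real admissible $\vk$ and put $E(q):=\|w_\vk(q)\|_2$. By \eqref{eq:difference}, $E$ is continuous on this ball. If $p_n$ lie in the ball and $\|p_n-p\|_\loc\to0$, then $w_\vk(p_n)\to w_\vk(p)$ for $\|\cdot\|_\omega$, and hence weakly in $L^2$. Since the map $w\mapsto w'+w^2-2\vk w$ is continuous from $L^2$ to $H^{-1}$, for such a sequence we have
\begin{gather}\label{eq:E}
E(p)\le\liminf E(p_n),\qquad\text{and}\qquad E(p_n)\to E(p)\ \Rightarrow\ \|p_n-p\|_{H^{-1}}\to0.
\end{gather}

\begin{proposition}\label{proposition:convergence}
Let $s_X\le s<0$, and let $q_n\in\cS$ converge to $q$ in $H^s$. Then, for every $T>0$, the solutions $\Phi_tq_n$ converge in $C([-T,T];H^s)$.
\end{proposition}
\begin{proof}
By Proposition~\ref{proposition:orbits}, the set $\{\Phi_tq_n\}_{n,t}$ is equicontinuous in $H^s$, and hence in $H^{s_X}$. It lies in some ball of $H^{-1}$ centered at $0$. We define $E$ on a larger ball containing the orbits of all the elements of $\cS$ in the first one.\\

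By Proposition~\ref{proposition:stability}, applied to pairs of subsequences, $\Phi_tq_n$ is Cauchy for $\|\cdot\|_\loc$, uniformly in $|t|\le T$. Its limit $q(t)$ belongs to $H^s$ and is continuous in $t$ for $\|\cdot\|_\loc$. Since $E$ is conserved along smooth solutions, \eqref{eq:E} gives
$$
E(q(t))\le\lim E(q_n)=E(q).
$$
To prove the opposite inequality, fix $t$ and choose $p_n\in\cS$ such that $p_n\to q(t)$ in $H^s$ and $\|p_n\|_{H^{-1}}\le\|q(t)\|_{H^{-1}}$. The sequences $\Phi_tq_n$ and $p_n$ satisfy the hypotheses of Proposition~\ref{proposition:stability}, so $\|q_n-\Phi_{-t}p_n\|_\loc\to0$. Therefore,
$$
E(q)\le\liminf E(\Phi_{-t}p_n)=\lim E(p_n)=E(q(t)).
$$
Thus $E(q(t))=E(q)$.\\

If $t_n\to t$, then \eqref{eq:E} now shows that both $\Phi_{t_n}q_n$ and $q(t_n)$ converge to $q(t)$ in $H^{-1}$. The same holds along any subsequence. Hence $\Phi_tq_n\to q(t)$ in $C([-T,T];H^{-1})$. By \eqref{eq:splitting} and equicontinuity, the convergence also holds in $C([-T,T];H^s)$.
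\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:line} and of part (1) of Theorem~\ref{theorem:circle}]
The limit in Proposition~\ref{proposition:convergence} depends only on $q$, as one sees by interlacing two approximating sequences. This defines the extension of the flow. If $q^{(j)}\to q$ in $H^s$, choose $p_j\in\cS$ within $1/j$ of $q^{(j)}$ whose solution is within $1/j$ of the solution with datum $q^{(j)}$. Proposition~\ref{proposition:convergence}, applied to $p_j$, shows that the extension is continuous.\\

Now let $X=\mbR$, and let $q_n(t)$ be smooth solutions whose data converge in $H^{-1}$. Write
$$
q_n=\big(q_n+2\kappa w_\kappa(q_n)\big)-2\kappa w_\kappa(q_n).
$$
By \eqref{eq:high smoothing}, the first term is uniformly small in $L^2(\mbR\times[-T,T],\sigma\,dx\,dt)$ when $\kappa$ is large. For fixed $\kappa$, the second term converges in this space by \eqref{eq:difference}. So $q_n$ converges in $L^2_\loc(\mbR^2)$, and we can pass to the limit in the equation.
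\end{proof}

\begin{remark}
For finite $N$, any real subspace of $\fh_N$ that is closed under squaring is preserved by the flow. So the well-posedness statements also hold for the real symmetric and the quaternionic KdV equations and, more generally, for the Jordan KdV systems \cite{Svi91} associated with Jordan subalgebras of $\fh_N$.
\end{remark}

\bigskip


\section{A discontinuity of the periodic flow below $H^{-1/2}$}

In this section, we prove part (2) of Theorem~\ref{theorem:circle} and then compare the proof with an explicit example. We take $X=\mbT$. Since $q\in\cS$, we may assume that $N$ is finite.\\

The mean of $q$ is conserved. For $q$ of mean zero, let $V:=\d_x^{-1}q$ be its primitive of mean zero, so that $\cA(q)=\int_\mbT qV\,dx$. Along a smooth solution, we have $V_t=-q''+3q^2-3\int_\mbT q^2dx$. Hence
\begin{gather}\label{eq:area}
\frac{d}{dt}\cA(q)=\int_\mbT[q,V_t]\,dx=-\int_\mbT[q,q']'\,dx=0.
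\end{gather}

\begin{proposition}\label{proposition:defect}
Let $q\in\cS$ have mean zero, let $B$ be a complex matrix, and put
$$
q_n:=q+\xi_n^{1/2}\left(Be^{i\xi_nx}+B^*e^{-i\xi_nx}\right),\qquad\xi_n:=2\pi n.
$$
Suppose that, for some $T>0$, we have $\Phi_tq_n\to\Phi_tq$ in the sense of distributions for all $t\in[0,T]$. Then $q(x)$ commutes with $\Gamma:=[B,B^*]$ for all $x$.
\end{proposition}
\begin{proof}
Write $q_n(t)$ and $q(t)$ for the solutions and put $p_n(t):=q_n(t)-q(t)$. The data are bounded in $H^{-1/2}$, so all the solutions lie in an invariant family. Thus $p_n(t)$ is uniformly bounded in $H^{-1/2}$. By the hypothesis, for each $t\in[0,T]$ it tends to zero in $H^s$ for all $s<-\frac12$.\\

Multiplication is bounded from $H^{-1/2}\times H^{1/2}$ to $H^{-1}$. After passing to a subsequence, we may therefore assume that
$$
\alpha_n:=p_n\,\d_x^{-1}p_n\to\alpha\qquad\text{weakly-$*$ in }L^\infty([0,T];H^{-1}).
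$$
Since $q(t)$ is smooth, \eqref{eq:area} gives, for each $t$,
$$
\int_\mbT\alpha_n\,dx=\cA(q_n(t))-\cA(q(t))+o(1)=\cA(q_n(0))-\cA(q(0))+o(1)=i\Gamma+o(1).
$$
Hence $\int_\mbT\alpha\,dx=i\Gamma$ for almost every $t$.\\

Fix a large real $\kappa$, and let $w_n,f_n$ and $w,f$ be the functions from Proposition~\ref{proposition:evolution} for the solutions $q_n$ and $q$. For each $t$, we have $w_n\to w$ in $L^2$ by \eqref{eq:difference}. By \eqref{eq:half}, the sequence is bounded in $H^{1/2}$, so it also converges in $L^4$. On functions of mean zero, the operator $R_\kappa-\d_x^{-1}$ has order $-2$. Therefore,
$$
e_n:=w_n-w-\d_x^{-1}p_n=(R_\kappa-\d_x^{-1})p_n-R_\kappa(w_n^2-w^2)\to0\quad\text{in }H^{1/2}.
$$
It follows that
$$
q_nw_n-qw-\alpha_n=p_nw+q(w_n-w)+p_ne_n\to0\quad\text{in }H^{-1}
$$
for each $t$, with a uniform bound. So $q_nw_n\to qw+\alpha$ weakly-$*$ in $L^\infty([0,T];H^{-1})$.\\

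By \eqref{eq:f bounded}, applied with $\vk=\kappa$, the functions $f_n^{\pm1}$ are locally uniformly bounded. By \eqref{eq:f}, the functions $f_n$ are bounded in $H^1_\loc$ and the functions $\d_tf_n$ are bounded in $H^{-2}_\loc$, uniformly in $t\in[0,T]$. By the Arzel\`a--Ascoli theorem, a subsequence of $f_n$ converges locally uniformly to an invertible matrix function $g$. Since $f_n'=w_nf_n$, it also converges in $L^2([0,T];H^1_\loc)$. Passing to the limit in \eqref{eq:f}, we get
\begin{gather}\label{eq:limit system}
g'=wg,\qquad g_t=-g'''+3qg'+3\alpha g.
\end{gather}
The first equation gives $g=fc$, where $c=c(t)$ is invertible and Lipschitz. The second one then becomes $3\alpha=fc_tc^{-1}f^{-1}$. Thus, for almost every $t$, the function $\alpha$ is smooth in $x$ and
$$
\alpha'=[w_\kappa(q),\alpha].
$$

The function $\alpha$ does not depend on $\kappa$, while $w_\kappa(q)\to0$ in $L^2$ as $\kappa\to\infty$. Letting $\kappa$ run through the large integers, we obtain $\alpha'=0$, so $\alpha=i\Gamma$. Consequently, $w_\kappa(q(t))$ commutes with $\Gamma$. By \eqref{eq:Riccati}, so does $q(t)$, for almost every $t$. By continuity, this also holds at $t=0$.
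\end{proof}

\begin{proof}[Proof of part (2) of Theorem~\ref{theorem:circle}]
For orthonormal vectors $a,b$ and $B=ab^*$, we have $[B,B^*]=aa^*-bb^*$. These matrices span the space of traceless Hermitian matrices, so one of them does not commute with some value of $q$. The corresponding data $q_n$ converge to $q$ in $H^s$ for all $s<-\frac12$, and Proposition~\ref{proposition:defect} gives the required property.
\end{proof}

\begin{remark}
The discontinuity also occurs for real symmetric $2\times2$ matrices. For $B=\left(\begin{smallmatrix}1&i\\i&-1\end{smallmatrix}\right)$, the perturbation is real and symmetric, and the only real symmetric matrices commuting with $[B,B^*]$ are the scalar ones.
\end{remark}

\bigskip

Let us finally compare the extra term in \eqref{eq:limit system} with a direct computation. Formally, a constant $\alpha=i\Gamma$ adds the rotation term $3i[\Gamma,q]$ to the right-hand side of \eqref{eq:ncKdV}. Take $N=3$ and $D=\diag(d_1,d_2,d_3)=\diag(0,\nu,\xi)$, where $0<\nu<\xi$ belong to $2\pi\mbZ$. The substitution $q=e^{iDx}Q(t)e^{-iDx}$ reduces \eqref{eq:ncKdV} to the system
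$$
\frac{dQ_{jk}}{dt}=i(d_j-d_k)^3Q_{jk}+3i(d_j-d_k)(Q^2)_{jk}.
$$
It has an exact solution whose only nonzero entries are $Q_{31}=\overline{Q_{13}}=\xi^{1/2}e^{i\xi^3t}$. This is the perturbation from Proposition~\ref{proposition:defect} with $\Gamma=\diag(-1,0,1)$. The linearization at this solution has modes with $Q_{12}$ proportional to $e^{i(\mu-\nu^3)t}$ and $Q_{32}$ proportional to $e^{i(\mu+\xi^3-\nu^3)t}$, where
$$
\mu^2+3\xi\nu(\xi-\nu)(\mu+3)=0.
$$
As $\xi\to\infty$, one root tends to $-3$. So a wave that tends to zero in $H^s$, $s<-\frac12$, shifts the frequency of a fixed low mode by $-3$, in agreement with the equality $3i[\Gamma,q]_{12}=-3iq_{12}$. We leave open whether the periodic flow extends to $H^{-1}$ once this rotation is removed.\\


\end{document}
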